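\documentclass{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\operatorname{E}}
\newcommand{\sets}{{\mathcal J}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\COP}{\mathrm{COP}}
\newcommand{\RES}{\mathrm{RES}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\Rlad}{{\mathcal R}^{\mathrm{ladder}}}
\newcommand{\Rfee}{{\mathcal R}^{\mathrm{fee}}}
\newcommand{\one}[1]{\mathbf 1\{#1\}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Multi-parameter Mechanism Design\\ under Arbitrary Downward-Closed Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study revenue maximization for a seller who faces many multi-parameter agents and an arbitrary downward-closed constraint on the services that can be provided together. Agents have subadditive valuations over independent services. Constant-factor approximations by simple mechanisms were known for matroid-like constraints and for limited supplies of items. None was known for general constraints, even with unit-demand agents.

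We show that the optimal revenue is, up to universal constants, the sum of two quantities. One is Myerson's revenue when every agent is split into single-parameter copies. The other is the welfare that can still be guaranteed when each agent, knowing only her own type, deletes one service. We also show that one of two mechanisms always earns a constant fraction of the optimum. The first is an auction in which each agent bids on a single service. The second posts entry fees and divides the services among the entrants by proportional fairness.

These mechanisms are Bayesian, and this is necessary. With $N$ services, unit-demand agents and independent values, every dominant-strategy mechanism can lose a factor of $\Omega(\log\log N)$.
\end{abstract}

\section{Introduction}

A society must choose one of $m$ venues for its annual dinner and can then sell any number of seats to its $n$ members. Each member has an independent value $v$ for each venue, with $\Pr[v\ge z]=1/z$ for $z=1,\dots,m$. How much can the society earn?

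The standard method for such questions is due to Chawla, Hartline, Malec and Sivan~\cite{CHMS}, building on~\cite{CHK}. It replaces each agent by single-parameter \emph{copies}, one per service, bounds the revenue by that of Myerson's auction~\cite{Mye} for the copies, and approximates that auction by sequential posted prices. Both steps break down once the seller's constraint is far from a matroid. At the dinner, every virtual value is $0$ or $m$ and has mean $1$, so the copies yield about $n$ when $n$ is large. But tickets to a randomly chosen venue, priced at $\frac12\ln m$, yield $\Omega(n\log m)$. Sequential pricing, in turn, can lose a factor of $\Omega(\log n/\log\log n)$ even with single-parameter agents~\cite{CHMS}.

Chawla et al.\ close their paper with two questions. Do other simple mechanisms work beyond matroid-like constraints? And what is a tight benchmark once the copies no longer give an upper bound? We answer both for every downward-closed constraint and all subadditive valuations over independent services.

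\paragraph{Ladders and entry fees.}
The dinner tickets sell because each member's value for a ticket is spread over many venues. We measure this effect by the \emph{residual welfare}. Let each agent delete one service as a function of her own type, and compute the expected optimal welfare of what remains. The residual welfare is the least value obtainable in this way. It turns out to be the only thing that the copies miss.

Two mechanisms suffice to collect the revenue. In the \emph{ladder auction}, each agent names one service and picks a bid from a posted list of prices. The feasible set with the largest total bid wins and pays threshold prices. In the \emph{entry-fee mechanism}, each agent is quoted one take-it-or-leave-it fee, and no other money changes hands. The entrants share the outcome so as to maximize their Nash welfare, weighted by their fees. Given the prior, this mechanism is specified by one number per agent.

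\paragraph{Related work.}
For unit-demand agents and matroid constraints, Chawla, Malec and Sivan~\cite{CMS} extend the copies bound to randomized mechanisms. Later work relaxes unit demand, for one agent~\cite{BILW,RW} and for many agents who compete for items in limited supply~\cite{Yao15,CDW16,CM,CZ}. For subadditive agents and $m$ items, D\"utting, Kesselheim and Lucier~\cite{DKL} obtain an $O(\log\log m)$ approximation in dominant strategies. Cai, Chen and Wu~\cite{CCW} obtain a constant in Bayes--Nash equilibrium. Theirs is the closest result to ours. It uses one auction per item, and so depends on the form of the constraint.

For general constraints, Cai, Daskalakis and Weinberg~\cite{CDW12} compute optimal mechanisms for additive agents by linear programming over the agents' types, which gives no comparison with simple formats. Alaei et al.~\cite{AFHH} give logarithmic approximations for downward-closed constraints on the set of agents served. Prophet inequalities cannot give a constant here; see~\cite{Zha} for the tight bounds. Yao~\cite{Yao17} shows that dominant strategies can cost revenue with independent additive values, but in that setting they cost only a constant factor~\cite{Yao15}.

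We borrow several ideas. Splitting revenue into a single-service part and the value of the remaining services goes back to~\cite{CMS,CDW16}. Matching types to surrogates is from~\cite{HKM,BH}, and its use with discounted prices is from~\cite{DW,RW}. The incentives in our entry-fee mechanism adapt the partial allocation mechanism of Cole, Gkatzelis and Goel~\cite{CGG}. Lemma~\ref{lem:expand} uses the stopping-time argument of Hoffmann-J{\o}rgensen~\cite{HJ}. Our lower bound is a layered construction, like those in~\cite{CHMS,Zha}. Finally, Cai, Li and Wu~\cite{CLW} pair separate selling with a proportional-share mechanism in a similar spirit, for consumer surplus with submodular agents and limited supply.

\paragraph{Our results.}
Write $\OPT$ for the optimal Bayesian revenue, $\COP$ for the revenue from the copies, and $\RES$ for the residual welfare. Theorem~\ref{thm:benchmark} shows that
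\[ \OPT=\Theta(\COP+\RES). \]
Theorem~\ref{thm:main} shows that the better of our two mechanisms is a $320$-approximation. Theorem~\ref{thm:dsic} shows that no constant is possible in dominant strategies. Table~\ref{tab} places these results beside earlier ones. We have not optimized the constants, and we do not claim that the mechanisms can be computed efficiently.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|c|l|}
\hline
Constraint & Agents & Solution concept & Gap & Reference\\
\hline\hline
Matroid & unit-demand & undominated strategies & $O(1)$ & \cite{CHMS,CMS}\\
Item supply & XOS & dominant strategies & $O(1)$ & \cite{CZ}\\
Item supply & subadditive & dominant strategies & $O(\log\log m)$ & \cite{DKL}\\
Item supply & subadditive & Bayes--Nash & $O(1)$ & \cite{CCW}\\
\hline
Downward closed & subadditive & Bayes--Nash & $\le 320$ & Theorem~\ref{thm:main}\\
Downward closed & unit-demand & dominant strategies & $\Omega(\log\log N)$ & Theorem~\ref{thm:dsic}\\
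\hline
\end{tabular}
\caption{Gaps from the optimal Bayesian revenue (in the first row, from the optimal dominant-strategy revenue).}
\label{tab}
\end{table}

\section{Problem set-up and preliminaries}

\subsection{The mechanism design problem}

There are $n$ agents and a set $J$ of $N$ services, partitioned into nonempty sets $J_1,\dots,J_n$. The services in $J_i$ are meant for agent $i$. The seller may provide any set in a nonempty downward-closed family $\sets\subseteq2^J$. A multi-item auction is the special case in which services are (agent, item) pairs and no item may be used twice.

Each service carries a random signal of finite support, and all signals are independent. The type $t_i$ of agent $i$ consists of the signals of $J_i$. Her value $v_i(t_i,A)$ for $A\subseteq J_i$ depends only on the signals of $A$, is zero for $A=\emptyset$, and is monotone and subadditive in $A$. This is the model of~\cite{RW}; it includes unit-demand and additive agents with independent values. We write $v_i(t_i,S)=v_i(t_i,S\cap J_i)$ for $S\subseteq J$. The singleton values $z_j=v_i(t_i,\{j\})$, $j\in J_i$, are independent. Utilities are quasilinear and agents are risk neutral.

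A \emph{lottery} $\pi$ is a random set of services, $v_i(t_i,\pi)$ is its expected value, and $\pi-j$ is the lottery with service $j$ removed. An \emph{allocation rule} maps type profiles to random feasible sets. It gives type $t_i$ an \emph{interim lottery} $\pi_i(t_i)$, obtained by drawing the other types from the prior. When an agent is fixed we drop her index and write $f$ for the distribution of her type.

We let $\OPT$ be the supremum of the expected revenue over all randomized, Bayesian incentive compatible (BIC), interim individually rational mechanisms. By the revelation principle, it bounds the revenue in any Bayes--Nash equilibrium of any mechanism that lets agents abstain.

\subsection{Two benchmarks}

Let $\sets_1$ consist of the sets in $\sets$ with at most one service per agent. The \emph{copies} instance has one single-parameter agent of value $z_j$ for each $j\in J$, and constraint $\sets_1$. We let $\COP$ be its optimal revenue over deterministic, truthful, ex post individually rational auctions. This is the revenue of Myerson's auction.

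A \emph{deletion rule} $d$ picks a service $d_i(t_i)\in J_i$ for every agent and type. The residual welfare and its interim version are
\[
\RES=\min_d\ \E\Big[\max_{S\in\sets}\sum_i v_i\big(t_i,S-d_i(t_i)\big)\Big],
\qquad
\RES^*=\max\ \sum_i\E\Big[\min_{j\in J_i}v_i\big(t_i,\pi_i(t_i)-j\big)\Big].
\]
The last maximum is over all allocation rules. Neither quantity involves incentives. The next two lemmas are proved in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:minimax}
$\RES^*\le\RES\le2\,\RES^*$.
\end{lemma}

\subsection{Price ladders}

Let $Q_j(z)=\Pr[z_j\ge z]$ and $R_j(z)=zQ_j(z)$, with $Q_j(\infty)=R_j(\infty)=0$. The \emph{ladder} of service $j$ is a set of prices, called rungs. It is empty if $z_j$ is always zero. Otherwise its top rung is the largest possible value of $z_j$. The rung below $b$ is the largest support point $z<b$ with $R_j(z)\ge2R_j(b)$, if there is one.

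The \emph{rounded value} $\tilde z_j$ is the highest rung not exceeding $z_j$, or $0$ if there is none. We also view it as a nonincreasing function $\tilde z_j(u)$ of a uniform quantile $u\in(0,1]$. The \emph{rounded welfare} is $\RW=\E[\max_{S\in\sets_1}\sum_{j\in S}\tilde z_j]$.

\begin{lemma}\label{lem:ladder}
\begin{itemize}
\item[(a)] If $z\ge0$ and $0\le u\le Q_j(z)$, then $\int_0^u\tilde z_j\ge uz/2$.
\item[(b)] For every rung $b$, $\E[\tilde z_j\one{z_j\ge b}]\le2R_j(b)$.
\item[(c)] $\COP/2\le\RW\le2\,\COP$.
\end{itemize}
\end{lemma}

\section{A reduction to agents who bid on one service}

A \emph{bid profile} is a collection of random bids, independent across agents, in which each agent bids on at most one of her services. Its \emph{worth} is the expectation of the largest total bid on a feasible set.

\begin{lemma}\label{lem:dom}
Let $B,B'$ be bid profiles and $\alpha\in(0,1]$. Suppose that for all $j$ and $b>0$, the probability of a bid of at least $b$ on $j$ under $B'$ is at least $\alpha$ times that under $B$. Then $B'$ has at least $\alpha$ times the worth of $B$.
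\end{lemma}
\begin{proof}
Keep each bid of $B$ independently with probability $\alpha$. The optimal set retains an $\alpha$ fraction of its total in expectation. For each agent and service, couple the surviving positive bids with the highest bids of $B'$ on that service, in order of size. Pair the remaining outcomes of $B'$ with the absence of a positive bid. Then $B'$ bids at least as much on every service.
\end{proof}

A \emph{quota vector} is a vector $q\ge0$ with $\sum_{j\in J_i}q_j\le1$ for all $i$. It defines a bid profile. Agent $i$ picks $j\in J_i$ with probability $q_j$, draws $u$ uniformly from $(0,q_j]$, and bids $\tilde z_j(u)$ on $j$. For a rung $b$, a bid of at least $b$ on $j$ thus has probability $\min\{q_j,Q_j(b)\}$. Let $W(q)$ be the worth of this profile. It is continuous in $q$, and we put $W^*=\max_qW(q)$.

\begin{theorem}\label{thm:reduction}
$\OPT\le4W^*+2\,\RES^*$.
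\end{theorem}
\begin{proof}
Fix a BIC, individually rational mechanism $M$ and an agent. Let $\pi(t)$, $P(t)$ and $U(t)\ge0$ be the interim lottery, payment and utility of type $t$. Let $d(t)$ be a service attaining $\delta(t)=\min_jv(t,\pi(t)-j)$. We first sell the same lotteries to an agent who cares only about $d(t)$.

Put $z(t)=v(t,\{d(t)\})$, $x(t,s)=\Pr[d(t)\in\pi(s)]$ and $w(t,s)=z(t)x(t,s)-P(s)/2$. Monotonicity gives $z(t)x(t,s)\le v(t,\pi(s))$, and subadditivity gives $z(t)x(t,t)\ge v(t,\pi(t))-\delta(t)$. With incentive compatibility, these imply
\[
w(t,s)\le U(t)+P(s)/2,\qquad w(t,t)\ge U(t)+P(t)/2-\delta(t).
\]
Let $\gamma\ge0$ maximize $\sum\gamma(t,s)w(t,s)$ subject to $\sum_s\gamma(t,s)\le f(t)$ and $\sum_t\gamma(t,s)\le f(s)$. Comparing $\gamma$ with the identity matching, and using $U\ge0$, gives $\sum\gamma(t,s)P(s)/2\ge\E[P]/2-\E[\delta]$.

By linear programming duality there are $\xi(t),c(s)\ge0$ with $\xi(t)+c(s)\ge w(t,s)$, and with equality when $\gamma(t,s)>0$. Set $P'(s)=P(s)/2+c(s)$. Then
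\begin{equation}\label{eq:newrev}
\sum_{t,s}\gamma(t,s)P'(s)\ge\E[P]/2-\E[\delta].
\end{equation}
Moreover, whenever $\gamma(t,s)>0$,
\begin{equation}\label{eq:newic}
z(t)x(t,s)-P'(s)\ge\max\{0,\ z(t)x(t,s')-P'(s')\}\quad\text{for all }s'.
\end{equation}

Now fix a service $j$ and consider the pairs $(t,s)$ with $\gamma(t,s)>0$ and $d(t)=j$. Number them $k=1,2,\dots$ in increasing lexicographic order of $(z(t),x(t,s))$. Denote their data by $s^k,z^k,x^k,P'^k,\gamma^k$, and put $x^0=P'^0=0$. For these pairs $x(t,s)$ depends only on $s$. So~\eqref{eq:newic} implies that $x^k$ is nondecreasing and that $P'^k-P'^{k-1}\le z^k(x^k-x^{k-1})$. The tail sums $u^k=\sum_{l\ge k}\gamma^l$ satisfy $u^k\le Q_j(z^k)$. By summation by parts and Lemma~\ref{lem:ladder}(a),
\begin{equation}\label{eq:abel}
\sum_k\gamma^kP'^k\le\sum_k(x^k-x^{k-1})u^kz^k
\le2\sum_k(x^k-x^{k-1})\int_0^{u^k}\tilde z_j
=2\sum_kx^k\int_{u^{k+1}}^{u^k}\tilde z_j.
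\end{equation}

Set $q_j=u^1$. Doing this for all agents and services defines a quota vector $q$. In its bid profile, let an agent who draws $j$ and $u\in(u^{k+1},u^k]$ report $s^k$ to $M$. Let an agent who draws no service report $s$ with probability proportional to $f(s)-\sum_t\gamma(t,s)$. The reports are independent and follow the prior. The expected total bid on the outcome of $M$ is therefore the sum over all services of $\sum_kx^k\int_{u^{k+1}}^{u^k}\tilde z_j$, and it is at most $W(q)$.

Summing~\eqref{eq:newrev} and~\eqref{eq:abel}, half the revenue of $M$ is at most $2W(q)+\sum_i\E[\delta_i]\le2W^*+\RES^*$.
\end{proof}

The same quantities bound the revenue from the copies.

\begin{lemma}\label{lem:copies}
$\COP\le2W^*+2\,\RES$.
\end{lemma}
\begin{proof}
Let $d$ attain $\RES$, and split the set attaining $\RW$ into deleted and undeleted services. The set has at most one service per agent, so the undeleted services contribute at most $\RES$. The deleted services contribute at most the worth of the profile in which agent $i$ bids her rounded value on $d_i(t_i)$. Let $q_j=\Pr[d_i(t_i)=j]$. In that profile, a bid of at least a rung $b$ on $j$ has probability at most $\min\{q_j,Q_j(b)\}$. By Lemma~\ref{lem:dom} its worth is at most $W(q)$. Hence $\RW\le W^*+\RES$, and Lemma~\ref{lem:ladder}(c) completes the proof.
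\end{proof}

\section{Ladder auctions}

Let $q$ attain $W^*$. For each service we define a random reserve $r_j$, which is a rung or $\infty$. If the ladder is empty, take $\infty$. If its lowest rung $b$ has $Q_j(b)\le q_j$, take $b$. Otherwise mix between two consecutive prices among the rungs and $\infty$ so that $\E[Q_j(r_j)]=q_j$. Finally, reset $r_j$ to $\infty$ with probability $1/2$. This ensures that
\begin{equation}\label{eq:reserve}
\Pr[z_j\ge r_j]\le q_j/2,\qquad
\Pr[z_j\ge\max\{r_j,b\}]=\tfrac12\min\{q_j,Q_j(b)\}\quad\text{for each rung }b.
\end{equation}
The ladder auction runs as follows.
\begin{enumerate}
\item Draw the reserves independently, and show each agent only her own.
\item Each agent abstains, or names one service $j$ and bids a rung $b\ge r_j$ of its ladder.
\item Provide the feasible set of named services with the largest total bid, breaking ties by a fixed order on $\sets$.
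\item Charge each winner the lowest permitted bid with which she would have won her service.
\end{enumerate}

An agent \emph{desires} $j$ if $z_j\ge r_j$. Her strategy is \emph{sincere} if she abstains when she desires nothing, and otherwise bids $\tilde z_j$ on some desired service $j$. She may choose that service in any way.

Every action is matched or beaten by a sincere one, whatever the others do. Indeed, once a desired service $j$ is named, the agent faces a threshold price on the ladder, so bidding $\tilde z_j$ is optimal and gives nonnegative utility. Abstaining or naming an undesired service gives at most zero. Hence an equilibrium of the finite game restricted to sincere strategies is a Bayes--Nash equilibrium of the auction. Let $\Rlad$ be the least expected revenue over all profiles of sincere strategies. It follows that $\Rlad\le\OPT$.

\begin{theorem}\label{thm:ladder}
$W^*\le16\,\Rlad$ and $W^*\le8\,\COP$.
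\end{theorem}
\begin{proof}
Fix sincere strategies, and let $W'$ be the worth of the resulting bid profile. By~\eqref{eq:reserve}, the owner of $j$ desires no other service with probability at least $1/2$, independently of $(z_j,r_j)$. So she bids at least a rung $b$ on $j$ with probability at least $\frac14\min\{q_j,Q_j(b)\}$. Lemma~\ref{lem:dom} gives $W'\ge W^*/4$. Since $W'\le\RW\le2\,\COP$, the second claim follows.

For the first, fix agent $i$ and condition on the other bids, which are independent of her type and reserves. Let $\rho_j$ be the lowest rung that is at least $r_j$ and would win $j$, or $\infty$ if there is none. It is a function of $r_j$. Her contribution to the winning total is at most $\sum_{j\in J_i}\tilde z_j\one{z_j\ge\rho_j}$. By Lemma~\ref{lem:ladder}(b), this has expectation at most $2\sum_j\E[R_j(\rho_j)]$. She pays $\rho_j$ whenever $z_j\ge\rho_j$ and she desires nothing else, so her expected payment is at least $\frac12\sum_j\E[R_j(\rho_j)]$. The revenue is therefore at least $W'/4$.
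\end{proof}

\section{Entry-fee mechanisms}

We now turn the residual welfare into revenue. The mechanism has one parameter $\beta_i\ge0$ per agent. It privately quotes agent $i$ the fee
\[
p_i=4^{K_i}\beta_i,\qquad \Pr[K_i=k]=2^{-k-1}\quad(k=0,1,\dots),
\]
where the $K_i$ are independent. If $\beta_i=0$, or if the fee exceeds the largest value the agent can have, she is turned away and we write $p_i=\infty$. Her \emph{state} $\theta_i=(t_i,p_i)$ takes finitely many values.

\subsection{Proportional fairness among the entrants}

The \emph{action} of an agent is her state if she enters, and $\out$ otherwise. A \emph{plan} consists of entry probabilities $e_i(\theta)$, equal to zero when $p=\infty$, and a map from action profiles to random feasible sets. Entry decisions are independent. Let $\pi_i(\theta)$ be the lottery of agent $i$ when she takes action $\theta=(t,p)$ and the others follow the plan, and let $V_i(\theta)=v_i(t,\pi_i(\theta))$. We choose the plan that maximizes
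\[
\Psi=\sum_i\E\Big[\one{i\text{ enters}}\;p_i\ln\frac{V_i(\theta_i)}{p_i}\Big],
\]
where agents who stay out contribute zero. Plans form a compact set and $\Psi$ is upper semicontinuous, so the maximum $\Psi^*$ is attained. Excluding everyone shows that $\Psi^*\ge0$. In particular $V_i(\theta)>0$ whenever $e_i(\theta)>0$. From now on, the \emph{permitted} actions are these states and $\out$.

Further private information cannot improve on this plan. A \emph{labeling} gives the agents independent discrete random labels $\lambda_i$, where $\lambda_i$ determines $\theta_i$.

\begin{lemma}\label{lem:jensen}
Take a labeling in which each label also determines whether the agent enters, and let $S$ be any random feasible set distributed jointly with the labels. If only agents with finite fees enter, then
\[
\Psi^*\ge\sum_i\E\Big[\one{i\text{ enters}}\;p_i\ln\frac{\E[v_i(t_i,S)\mid\lambda_i]}{p_i}\Big].
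\]
\end{lemma}
\begin{proof}
Form the plan with the same entry probabilities that draws $S$ from its conditional distribution given the action profile. Its value $V_i(\theta)$ is the average of $\E[v_i(t_i,S)\mid\lambda_i]$ over the entering labels with state $\theta$. The claim follows from concavity of the logarithm.
\end{proof}

For a permitted action $\theta=(t,p)$, define the \emph{normalized valuation} $\hat v_i(S)=p\,v_i(t,S)/V_i(\theta)$. For $\out$, put $\hat v_i=0$. With entry fixed, the first-order change in $\Psi$ from changing the allocation is the change in $\E[\sum_i\hat v_i(S)]$. So the optimal plan maximizes $\sum_i\hat v_i(S)$ on every action profile of positive probability. We redefine it to do so on all other permitted profiles too, and to give nothing to agents who stay out. This leaves $\Psi$ and the normalized valuations unchanged.

Let $O_i(a)$ be the expectation of $\sum_{l\ne i}\hat v_l(S)$ when $i$ takes action $a$ and the others follow the plan. Her expected externality is $C_i(a)=O_i(\out)-O_i(a)$. Since the plan maximizes normalized welfare, $O_i(\theta)\le O_i(\out)\le O_i(\theta)+p$. Thus $0\le C_i(\theta)\le p$. The entry-fee mechanism runs as follows.
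\begin{enumerate}
\item Each agent stays out, or pays $p_i$ and reports a type $t$ for which $\theta_i=(t,p_i)$ is permitted.
\item Select a feasible set of maximum normalized welfare, breaking ties as in the plan.
\item Give each entrant her selected services with probability $\exp(-C_i(\theta_i)/p_i)\in[1/e,1]$, and nothing otherwise.
\end{enumerate}

\begin{theorem}\label{thm:bic}
Entering with probability $e_i(\theta_i)$ and reporting truthfully is a Bayes--Nash equilibrium.
\end{theorem}
\begin{proof}
Fix agent $i$ in state $\theta=(t,p)$ with $p<\infty$. For an available action $a\ne\out$ put $\ell(a)=p\ln(v_i(t,\pi_i(a))/p)$, and put $\ell(\out)=0$. Let $g(a)=\ell(a)-C_i(a)$. Her expected utility from $a$ is $p(e^{g(a)/p}-1)$. So it suffices to show that any action $a$ which the plan uses with positive probability in state $\theta$ maximizes $g$.

Suppose that $g(a')>g(a)$. Label each agent by her state and action. Move a small probability mass $\varepsilon$ of agent $i$ from the label $(\theta,a)$ to the label $(\theta,a')$, counting her as an entrant there if $a'\ne\out$. Apply the plan's allocation map to the resulting actions, and consider the sum in Lemma~\ref{lem:jensen}.

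At $\varepsilon=0$ the sum equals $\Psi^*$. The term of agent $i$ changes by $\varepsilon(\ell(a')-\ell(a))$. The interim values of the other entrants are positive and change linearly in $\varepsilon$. Their terms therefore change in total by $\varepsilon(O_i(a')-O_i(a))+O(\varepsilon^2)$. The sum becomes $\Psi^*+\varepsilon(g(a')-g(a))+O(\varepsilon^2)$, which contradicts the lemma for small $\varepsilon$.
\end{proof}

Let $\Rfee=\sum_i\E[p_i\one{i\text{ enters}}]\le\OPT$ be the revenue in this equilibrium. It is large whenever \emph{some} allocation, truthful or not, gives many agents a good deal.

\begin{lemma}\label{lem:compare}
Take any labeling and any random feasible set $S'$ distributed jointly with it. Call agent $i$ \emph{content} if $\E[v_i(t_i,S')\mid\lambda_i]\ge4p_i$. Then $\Rfee\ge\frac12\sum_i\E[p_i\one{i\text{ is content}}]$.
\end{lemma}
\begin{proof}
Let $T$ denote the last sum. Run the optimal plan on the same states with fresh randomness, and append its entry decisions to the labels. Output the plan's set or $S'$, each with probability $1/2$. Let an agent enter if the plan says so or if she is content.

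An entrant of the plan keeps at least half her value, and so loses at most $p_i\ln2$ in the sum of Lemma~\ref{lem:jensen}. Every new entrant has value at least $2p_i$, and so adds at least $p_i\ln2$. The fees of the new entrants total at least $T-\Rfee$ in expectation. Hence $\Psi^*\ge\Psi^*-\Rfee\ln2+(T-\Rfee)\ln2$.
\end{proof}

\subsection{Collecting the residual welfare}

So far this section has not used independence between the services of one agent. It enters through the next lemma. If some types like their lotteries even after losing any one service, then many more types like those lotteries as well.

\begin{lemma}\label{lem:expand}
Fix an agent, a number $y>0$ and a set $G$ of her types. Suppose that each $s\in G$ has a lottery $\pi(s)$ with $v(s,\pi(s)-j)\ge y$ for all $j$. Let $\Gamma(G)$ be the set of types $t$ with $v(t,\pi(s))\ge y/2$ for some $s\in G$. Then $f(\Gamma(G))\ge\sqrt{f(G)}$.
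\end{lemma}
\begin{proof}
Assume $G\ne\emptyset$ and number the agent's services $1,\dots,m$. The function $F(t,A)=\max_{s\in G}v(t,\pi(s)\cap A)$ is monotone and subadditive in $A$, and it depends only on the signals of $A$. Let $E_k$ be the event that $k$ is the least index with $F(t,\{1,\dots,k\})\ge y/2$. These events partition $\Gamma(G)$, which contains $G$.

Let $t\in G\cap E_k$. Then $F(t,\{1,\dots,m\}-k)\ge y$ and $F(t,\{1,\dots,k-1\})<y/2$, so $F(t,\{k+1,\dots,m\})>y/2$. This last event is independent of $E_k$ and is contained in $\Gamma(G)$. Therefore $f(G)\le\sum_kf(E_k)f(\Gamma(G))=f(\Gamma(G))^2$.
\end{proof}

\begin{theorem}\label{thm:fee}
There are parameters $\beta_1,\dots,\beta_n$ for which $\RES^*\le128\,\Rfee$.
\end{theorem}
\begin{proof}
Let $X$ be an allocation rule attaining $\RES^*$. In this proof $\pi_i$ denotes its interim lotteries. Put $\delta_i(s)=\min_jv_i(s,\pi_i(s)-j)$, $\mu_i=\E[\delta_i]$ and $\beta_i=\mu_i/16$.

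Fix an agent with $\mu>0$. For $k\ge0$ let $y_k=4^k\mu/2$, which is eight times the fee $4^k\beta$. Let $G_k=\{s:y_k\le\delta(s)<4y_k\}$. Types outside these sets contribute at most $\mu/2$ to $\E[\delta]$, so $\sum_ky_kf(G_k)\ge\mu/8$. Choose $\alpha\in(0,1]$ with
\[
\alpha\sum_ky_kf(G_k)=\mu/8.
\]
Then $\alpha f(G_k)\le\mu/(8y_k)=4^{-k-1}$. For every $G\subseteq G_k$, Lemma~\ref{lem:expand} with $y=y_k$ gives
\[
\alpha f(G)\le\sqrt{\alpha f(G_k)}\,\sqrt{f(G)}\le2^{-k-1}f(\Gamma(G)).
\]
This is Hall's condition for a fractional matching. So there are weights $\gamma_k(t,s)\ge0$, supported on pairs with $s\in G_k$ and $v(t,\pi(s))\ge y_k/2$, such that
\[
\sum_t\gamma_k(t,s)=\alpha f(s)\quad(s\in G_k),\qquad\sum_s\gamma_k(t,s)\le2^{-k-1}f(t).
\]
The last bound is the probability that the agent has type $t$ and $K=k$. The sets $G_k$ are disjoint and $\alpha\le1$. Pairing the leftover masses arbitrarily, we can thus couple $(t,K)$ with a \emph{surrogate} $s\sim f$ so that each triple $(t,k,s)$ has probability at least $\gamma_k(t,s)$. An agent with $\mu=0$ is her own surrogate.

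Do this independently for all agents, use $(t_i,K_i,s_i)$ as the label, and let $S'$ be the outcome of $X$ on the surrogates. The surrogates follow the prior, so $\E[v_i(t_i,S')\mid\lambda_i]=v_i(t_i,\pi_i(s_i))$. If $\gamma_k(t,s)>0$, this is at least four times the fee, so the agent is not turned away and is content. Hence
\[
\E[p_i\one{i\text{ is content}}]\ge\sum_k\alpha f(G_k)\,y_k/8=\mu_i/64.
\]
Since $\sum_i\mu_i=\RES^*$, Lemma~\ref{lem:compare} completes the proof.
\end{proof}

\section{Approximations for the multi-parameter setting}

\subsection{Approximation through Bayesian mechanisms}

\begin{theorem}\label{thm:main}
For subadditive agents with independent services and any downward-closed constraint, there are a ladder auction and an entry-fee mechanism with
\[ \OPT\le64\,\Rlad+256\,\Rfee. \]
In particular, the better of the two is a $320$-approximation.
\end{theorem}
\begin{proof}
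Substitute Theorems~\ref{thm:ladder} and~\ref{thm:fee} into Theorem~\ref{thm:reduction}.
\end{proof}

\begin{theorem}\label{thm:benchmark}
In the same setting,
\[ \frac{\COP+\RES}{800}\le\OPT\le32\,\COP+2\,\RES. \]
\end{theorem}
\begin{proof}
The upper bound follows from Theorem~\ref{thm:reduction}, since $W^*\le8\,\COP$ and $\RES^*\le\RES$. For the lower bound, Theorem~\ref{thm:ladder} gives $W^*\le16\,\OPT$. Theorem~\ref{thm:fee} and Lemma~\ref{lem:minimax} give $\RES\le256\,\OPT$. By Lemma~\ref{lem:copies}, $\COP+\RES\le2W^*+3\,\RES\le800\,\OPT$.
\end{proof}

\subsection{The limits of dominant strategies}

A mechanism is \emph{dominant-strategy truthful} if, for all reports of the others, truthful reporting maximizes an agent's utility in expectation over the mechanism's coins. Theorem~\ref{thm:main} has no analogue for such mechanisms, however complicated they may be.

\begin{theorem}\label{thm:dsic}
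There are instances with an arbitrarily large number $N$ of services, unit-demand agents, independent values and a downward-closed constraint, in which every randomized, dominant-strategy truthful, interim individually rational mechanism earns $O(\OPT/\log\log N)$.
\end{theorem}

The proof is in Appendix~\ref{app:dsic}. It stacks many layers of the dinner example, with the choices of earlier layers determining the venue for later ones. An agent who knows only her own type sees a random venue, so every layer pays high entry fees. Once the other reports are fixed, a venue chosen to please an earlier layer is nearly predictable. A dominant-strategy mechanism can then collect the high fees from only one layer's worth of agents.

\section{Discussion}

With independent services and subadditive values, the structure of a downward-closed constraint does not affect whether simple formats can approximate the optimal revenue. It does affect which solution concept is needed. Some form of independence is necessary, since with arbitrary correlation no menu of bounded size guarantees a positive fraction of the optimum, even for one agent and two items~\cite{HN}.

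Three questions remain. First, can our parameters, normalizations and delivery probabilities be computed efficiently from samples and a welfare oracle? Second, the ladder auction's guarantee holds for all sincere play, but the entry-fee guarantee holds in the equilibrium we construct. Is there a format that works in every equilibrium? Third, is $\log\log N$ the true cost of dominant strategies?

\begin{thebibliography}{99}\small
\bibitem{AFHH} S. Alaei, H. Fu, N. Haghpanah, J. Hartline. The simple economics of approximately optimal auctions. FOCS 2013.
\bibitem{BILW} M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.
\bibitem{BH} X. Bei, Z. Huang. Bayesian incentive compatibility via fractional assignments. SODA 2011.
\bibitem{CCW} Y. Cai, Z. Chen, J. Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. FOCS 2023.
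\bibitem{CDW12} Y. Cai, C. Daskalakis, S. M. Weinberg. Optimal multi-dimensional mechanism design: reducing revenue to welfare maximization. FOCS 2012.
\bibitem{CDW16} Y. Cai, N. Devanur, S. M. Weinberg. A duality-based unified approach to Bayesian mechanism design. STOC 2016.
\bibitem{CLW} Y. Cai, Y. Li, J. Wu. Artificial currency and separate selling: a constant approximation for consumer surplus. arXiv:2611.14509, 2026.
\bibitem{CZ} Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.
\bibitem{CHK} S. Chawla, J. Hartline, R. Kleinberg. Algorithmic pricing via virtual valuations. EC 2007.
\bibitem{CHMS} S. Chawla, J. Hartline, D. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. STOC 2010; arXiv:0907.2435.
\bibitem{CMS} S. Chawla, D. Malec, B. Sivan. The power of randomness in Bayesian optimal mechanism design. EC 2010.
\bibitem{CM} S. Chawla, J. B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. EC 2016.
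\bibitem{CGG} R. Cole, V. Gkatzelis, G. Goel. Mechanism design for fair division. EC 2013.
\bibitem{DW} C. Daskalakis, S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. EC 2012.
\bibitem{DKL} P. D\"utting, T. Kesselheim, B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.
\bibitem{HN} S. Hart, N. Nisan. Selling multiple correlated goods: revenue maximization and menu-size complexity. J. Economic Theory 183, 2019.
\bibitem{HKM} J. Hartline, R. Kleinberg, A. Malekian. Bayesian incentive compatibility via matchings. SODA 2011.
\bibitem{HJ} J. Hoffmann-J{\o}rgensen. Sums of independent Banach space valued random variables. Studia Math.\ 52, 1974.
\bibitem{Mye} R. Myerson. Optimal auction design. Math.\ Oper.\ Res.\ 6, 1981.
\bibitem{RW} A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.
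\bibitem{Yao15} A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.
\bibitem{Yao17} A. C.-C. Yao. On solutions for the maximum revenue multi-item auction under dominant-strategy and Bayesian implementations. arXiv:1607.03685, 2016.
\bibitem{Zha} H. Zhang. Tight bounds for downward-closed prophet and secretary problems. arXiv:2611.16880, 2026.
\end{thebibliography}

\appendix

\section{Benchmarks and ladders}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:minimax}]
For any allocation rule and any deletion rule $d$, we have $\min_jv_i(t_i,\pi_i(t_i)-j)\le v_i(t_i,\pi_i(t_i)-d_i(t_i))$. Summing and taking expectations gives $\RES^*\le\RES$.

Conversely, the minimax theorem gives probability vectors $w_i(t_i)$ on $J_i$ such that the outcome $S$ of every allocation rule satisfies
\[
\E\Big[\sum_i\sum_{j\in J_i}w_{ij}(t_i)\,v_i(t_i,S-j)\Big]\le\RES^*.
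\]
Let $d_i(t_i)$ be a service of largest weight. It suffices to show, for a fixed agent, type and set $S$, that $\sum_jw_jv(S-j)\ge v(S-d)/2$.

Let $k$ minimize $v(S-k)$. If $k=d$ the claim is clear. Otherwise $w_k\le1/2$. Let $k'$ be a minimizer among the other services. Since $S=(S-k)\cup(S-k')$,
\[
\sum_jw_jv(S-j)\ge\tfrac12\big(v(S-k)+v(S-k')\big)\ge\tfrac12v(S)\ge\tfrac12v(S-d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
(a) We may assume $u,z>0$. Rounding $z$ up to the next support point preserves $Q_j(z)$, so we may also assume that $z$ is in the support. By construction, the lowest rung $b\ge z$ has $R_j(b)\ge R_j(z)/2$. Hence $\int_0^{Q_j(z)}\tilde z_j\ge R_j(b)\ge Q_j(z)\,z/2$. As $\tilde z_j$ is nonincreasing, its average over $(0,u]$ is also at least $z/2$.

(b) The expectation is at most the sum of $R_j(b')$ over the rungs $b'\ge b$. These terms fall by a factor of at least two at each step up.

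(c) Given the other values, a deterministic truthful auction serves copy $j$ exactly when $z_j\ge z$, for some threshold $z$. It earns at most $R_j(z)$ from that copy, and by (a) this is at most $2\E[\tilde z_j\one{z_j\ge z}]$. So $\COP\le2\,\RW$. Conversely, maximize rounded welfare among the copies of positive rounded value, with fixed tie-breaking. This rule is monotone and its finite thresholds are rungs. By (b), threshold payments earn at least $\RW/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dsic}: a gap example for dominant strategies}\label{app:dsic}

\paragraph{The instance.}
Fix an integer $L\ge8$ and put $H=2^L$, $\kappa=H^4$ and $D=H^5$. Take the complete $D$-ary tree with levels $0,\dots,L$, and give each node $H$ \emph{slots}. A \emph{coloring} assigns one of $\kappa$ colors to each slot. A \emph{history} at a node of level $\ell\ge1$ is a coloring of the slots of its strict ancestors. There are $h_\ell=\kappa^{H\ell}$ such histories.

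Each slot at level $\ell\ge1$ has $n_\ell=h_\ell/H$ agents of its own; the root has none. Each agent has one service for every pair consisting of a history at her node and a color for her slot. A set of services is feasible if it has at most one service per slot and all its services agree with a single coloring. This constraint is downward closed and gives each agent at most one service.

A service at level $\ell$ has value $D^{-\ell}Z$. The variables $Z\in\{0,2,4,8,\dots,H\}$ are independent, with
\[
\Pr[Z\ge2^a]=\frac{2^{-a}}{\kappa n_\ell}\qquad(a=1,\dots,L).
\]
There are $N=2^{O(HL^2)}$ services, so $L=\Omega(\log\log N)$.

A slot has $\kappa n_\ell$ services with any given history. The maximum $M$ of their variables $Z$ satisfies $\frac342^{-a}\le1-e^{-2^{-a}}\le\Pr[M\ge2^a]\le2^{-a}$. Consequently
\begin{equation}\label{eq:M}
3L/8\le\E[M]\le L,\qquad\E[M^2]\le2H.
\end{equation}

\paragraph{The Bayesian revenue is at least $HL^2/512$.}
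Color the root uniformly at random and move down the tree. In each slot, provide a most valuable service with the current history, breaking ties uniformly, and adopt its color. By symmetry, the history at each node is uniform. It is also independent of the values at that node.

Each service at level $\ell$ therefore has interim probability at most $1/h_\ell$. Deleting it costs its owner at most $D^{-\ell}H/h_\ell=D^{-\ell}/n_\ell$. By~\eqref{eq:M}, each of the $HD^\ell$ slots at level $\ell$ contributes at least $D^{-\ell}(3L/8-1)\ge D^{-\ell}L/4$ to $\RES^*$. So $\RES^*\ge HL^2/4$, and Theorem~\ref{thm:fee} gives $\OPT\ge HL^2/512$.

\paragraph{What a dominant-strategy mechanism can charge for.}
Call a history at node $w$ \emph{marked} if it agrees with some service of nonzero value at a strict ancestor of $w$. Call a service marked if its history is. A given history is marked with probability at most $HL/\kappa$. The marks at $w$ depend only on the values at its strict ancestors.

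Fix an agent at level $\ell$ and the values of all the other agents. This fixes which of her services are marked. Let $U_0$ be the utility of her all-zero type. Every type has utility at least $U_0$, and interim individual rationality gives $\E[U_0]\ge0$, where the expectation is over the other agents.

Consider her types in which a given service $j$ is the only marked service of nonzero value, and fix her unmarked values. Let $U_a$ be her utility, and $x_a$ her probability of receiving $j$, when $j$ has $Z=2^a$. Truthfulness gives $U_{a+1}\ge U_a+D^{-\ell}2^ax_a$ for $1\le a<L$. For these $a$ we also have $\Pr[Z>2^a]=\Pr[Z=2^a]$. Hence
\[
\sum_{a=1}^L\Pr[Z=2^a]\,(U_a-U_0)\ \ge\ \sum_{a=1}^{L-1}\Pr[Z=2^a]\,D^{-\ell}2^ax_a.
\]
Thus, in expectation, she keeps as utility all the value she gets from such a service when $Z<H$. Revenue is welfare minus utility. So the revenue is at most the expected value of the provided nonzero services of three kinds:
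\begin{itemize}
\item[(a)] those with $Z=H$;
\item[(b)] unmarked services;
\item[(c)] services whose owner has another marked service of nonzero value.
\end{itemize}

\paragraph{The dominant-strategy revenue is at most $5HL$.}
For a node $w$ and a history $\eta$, consider the services at $w$ with history $\eta$. Let $A_w(\eta)$ and $C_w(\eta)$ be $H$ times the number of slots that have such a nonzero service of kind (a) and of kind (c), respectively. Let $B_w(\eta)$ be the sum of the maxima $M$ over the $H$ slots. Put
\[
Y_w(\eta)=A_w(\eta)+(B_w(\eta)-HL)^++C_w(\eta)\in[0,3H^2].
\]
Fix a coloring that agrees with the outcome, and let $\eta_w$ be its history at $w$. A provided service of nonzero value marks $\eta_w$ at every strict descendant $w$ of its node. So the nodes that provide a nonzero service of kind (b) form an antichain, and their weights $D^{-\ell(w)}$ sum to at most $1$. It follows that
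\begin{equation}\label{eq:dsic}
\text{revenue}\ \le\ HL+\E\Big[\sum_{w\ne\text{root}}D^{-\ell(w)}Y_w(\eta_w)\Big].
\end{equation}

Fix a node $u$ at level $\ell-1$. Its $D$ children share one history. Condition on the values at $u$ and its ancestors. This fixes the fraction $\varphi$ of the children's histories that are marked, and $\E[\varphi]\le HL/\kappa$. For each fixed $\eta$, the variables $Y_w(\eta)$ of the children are now independent. Their conditional means are bounded by
\[
\E[A_w(\eta)]\le H,\qquad
\E[(B_w(\eta)-HL)^+]\le\sqrt{\operatorname{Var}B_w(\eta)}\le2H,\qquad
\E[C_w(\eta)]\le H^2\,\frac{\kappa n_\ell\cdot\varphi h_\ell\kappa}{(\kappa n_\ell)^2}=H^3\varphi.
\]
The second bound uses~\eqref{eq:M}. The third is a union bound over pairs consisting of a service with history $\eta$ and another marked service of the same owner.

By Hoeffding's lemma, the expected maximum of $h$ centered averages, each of $D$ independent variables in $[0,3H^2]$, is at most $3H^2\sqrt{\ln h/(2D)}$. Since $\ln h_\ell\le3HL^2$, this is at most $4L$ for $h=h_\ell$. Removing the conditioning,
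\[
\E\Big[\max_\eta\frac1D\sum_{w\text{ child of }u}Y_w(\eta)\Big]\le3H+H^3\E[\varphi]+4L\le3H+5L\le4H.
\]
Each of the $L$ levels therefore contributes at most $4H$ to the expectation in~\eqref{eq:dsic}. The revenue is at most $5HL\le2560\,\OPT/L$, which proves the theorem.\qed

\end{document}
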